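\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{thrmx}{Theorem}
\renewcommand{\thethrmx}{\Alph{thrmx}}
\newtheorem{corx}{Corollary}
\renewcommand{\thecorx}{\Alph{corx}}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thrm]{Remark}

\newcommand{\tX}{\widetilde{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title[A sharp $L^p$ fibration theorem]{Hodge-index concavity and a sharp $L^p$ fibration theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Motivated by the Hodge-Riemann relations for degenerate polarizations, we extend Gromov's $L^2$ fibration theorem to the optimal range of exponents. A non-amenable quotient of the fundamental group of a projective manifold, of Shafarevich dimension $m\geq 2$, has no first $\ell^p$-cohomology for $1<p\leq 2m$. The bound is sharp for every $m$. In particular, a non-zero class with $p\leq 4$ forces a fibration over a curve. The proof rests on a concavity property of jet determinants on the covering.
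\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The HRR and Gromov's theorem}
Let $\Gamma$ be a group with a finite symmetric generating set $S$. For $u:\Gamma\to\mathbb{R}$, let $\delta u(g,s)=u(gs)-u(g)$, a function on $\Gamma\times S$. For $1<p<\infty$, the first $\ell^p$-cohomology of $\Gamma$ is
\[
H^1(\Gamma,\ell^p\Gamma)=\{u \mid \delta u\in\ell^p\}/(\ell^p\Gamma+\mathbb{R}).
\]
It is a quasi-isometry invariant, and for non-amenable groups its vanishing becomes a stronger condition as $p$ grows. We refer to \cite{Pansu,BMV} for background.

Assume that $\Gamma$ is the fundamental group of a compact K\"ahler manifold $X$, and that it is non-amenable. A theorem of Gromov \cite{Gromov}, see also Arapura-Bressler-Ramachandran \cite{ABR}, says that if $H^1(\Gamma,\ell^2\Gamma)\neq 0$, then $X$ fibers over a curve and the fundamental group of a general fiber has finite image in $\Gamma$. This is a basic application of the Hodge-Riemann bilinear relations (HRR) on the universal covering. Other results of this kind are in \cite{NR01,DG}.

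The proof needs the exponent $2$ twice: for the K\"ahler identities on harmonic forms, and for the convergence of the Hodge-Riemann form. Some restriction on the exponent is necessary. By Pansu \cite{Pansu}, a cocompact lattice in $PU(m,1)$, $m\geq 2$, has non-zero first $\ell^p$-cohomology exactly when $p>2m$.

\subsection{The main result}
We show that these lattices are extremal. Let $X$ be a connected projective manifold and let $\Gamma$ be a quotient of $\pi_1(X)$. By Campana \cite{Campana} and Koll\'ar \cite{Kollar}, there is an almost holomorphic dominant map with connected fibers $sh_\Gamma:X\dashrightarrow Sh_\Gamma(X)$ with the following property. An irreducible subvariety through a very general point lies in a fiber if and only if the fundamental group of its normalization has finite image in $\Gamma$. We call $\dim Sh_\Gamma(X)$ the \emph{Shafarevich dimension} of $(X,\Gamma)$.

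\begin{thrmx}\label{thrm main}
Let $(X,\Gamma,m)$ be as in one of the following cases:
\begin{enumerate}
\item $X$ is a projective manifold, $\Gamma$ is a quotient of $\pi_1(X)$, and $m$ is the Shafarevich dimension of $(X,\Gamma)$;
\item $X$ is a compact K\"ahler manifold of dimension $m$ whose K\"ahler form is exact on the universal covering (for example, $X$ is aspherical), and $\Gamma=\pi_1(X)$.
\end{enumerate}
If $\Gamma$ is non-amenable and $m\geq 2$, then
\[
H^1(\Gamma,\ell^p\Gamma)=0\qquad\text{for every } 1<p\leq 2m.
\]
\end{thrmx}

The group need not be linear, residually finite or hyperbolic, and there is no assumption on curvature. We know of no earlier result in this generality for any fixed $p>2$.

\begin{rmk}
The range is optimal for each $m$. On the ball $\mathbb{B}^m$ with the Bergman metric, $f=\operatorname{Re}z_1$ satisfies $|df|^2\leq C(1-|z|^2)$, and the volume density is a multiple of $(1-|z|^2)^{-m-1}$. Thus $df\in L^p$ for all $p>2m$, while $f$ has no limit at infinity. The case $m=1$ must be excluded because of surface groups.
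\end{rmk}

\subsection{Fibrations and critical exponents}
The first consequence is that, on projective manifolds, Gromov's theorem holds up to $p=4$ and no further.

\begin{corx}\label{cor fibration}
Let $X$ be a projective manifold and let $\Gamma$ be a non-amenable quotient of $\pi_1(X)$. Assume that $H^1(\Gamma,\ell^p\Gamma)\neq 0$ for some $1<p\leq 4$. Then there is a holomorphic map with connected fibers from $X$ onto a curve, such that the fundamental group of a general fiber has finite image in $\Gamma$. If $\Gamma=\pi_1(X)$, then the quotient of $\Gamma$ by a finite normal subgroup is a cocompact Fuchsian group.
\end{corx}

An isometric action on a $\mathrm{CAT}(-1)$ space is called non-elementary if it has two loxodromic elements without a common endpoint.

\begin{corx}\label{cor exponent}
Let $(X,\Gamma,m)$ be as in case (1) or (2), with $m\geq 2$. For every non-elementary isometric action of $\Gamma$ on a $\mathrm{CAT}(-1)$ space with base point $o$,
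\[
\sum_{\gamma\in\Gamma}e^{-2m\dist(o,\gamma o)}=\infty.
\]
In particular, the critical exponent is at least $2m$.
\end{corx}

For cocompact lattices in $PU(m,1)$, lower bounds of this type go back to Pansu, Hamenst\"adt and Bourdon, see \cite{Pansu,Hamenstadt,Bourdon}.

\subsection{About the proof}
Xiao \cite{XiaoIndex,XiaoHRR} proved that the HRR persist for polarizations which are only $m$-positive or which degenerate, and proposed to apply such relations to the topology of fibrations. Our starting point is a local consequence of his Hodge-index theorem: lowering the potential of the polarization inside a domain can only lower the Dirichlet energy of given boundary values (Proposition \ref{prop dirichlet}). No global $L^2$ condition is involved.

The proof uses a quantized form of this fact. On the covering, we take the Gram determinant of the jets of order $aA$ of sections of $L^a$ at a point $y$, where $L$ is a positive line bundle. Its normalized logarithm is plurisubharmonic in $y$, with curvature of size $A$ for cohomological reasons. As $a\to\infty$, it becomes concave in the metric of $L$. Its derivative with respect to the metric is a probability measure $\mu_y$ of density at most $CA^{-m}$. These three properties bound the variation of $\mu_y$ in $y$, and $2m$ is the exponent at which the powers of $A$ cancel.

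Several ingredients are borrowed. The concavity is proved by the method of Witt Nystr\"om's Chebyshev transform \cite{WN14,WN18}, which goes back to Zaharjuta. The second variation formula is a variant of Berndtsson's curvature computation \cite{Berndtsson}. The measures $\mu_y$ are limits of partial Bergman densities, as in \cite{RWN}. Imposing finitely many conditions on an infinite-dimensional space of $L^2$ sections is a known device on coverings, see \cite{NR98,Takayama}. For random walks and boundary values in $\ell^p$-cohomology, see \cite{Gournay}.

\section{Preliminaries}

\subsection{Polarized coverings}
Until the end of Section \ref{sec global}, $(X,\omega)$ is a compact K\"ahler manifold of dimension $n\geq 2$, and $\tX\to X$ is a connected Galois covering with group $\Gamma$. We write $\omega$ also for its lift, and put $dd^c=i\partial\bar\partial$, $\Delta=\tr_\omega dd^c$ and $dV=\omega^n/n!$. We assume:
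\begin{itemize}
\item[(H1)] there is a Hermitian holomorphic line bundle $L$ on $\tX$ with curvature $i\Theta(L)=\omega$, and every $\gamma\in\Gamma$ lifts to a holomorphic isometry of $L$;
\item[(H2)] some point $y_0\in\tX$ lies on no irreducible compact analytic subset of positive dimension.
\end{itemize}
The lifts in (H1) are not required to form an action.

Let $\cB$ be the space of smooth real functions $f$ on $\tX$ such that $f$, $df$ and $dd^cf$ are bounded. Fix $0\leq\chi\in C_c^\infty(\tX)$ with $\sum_g\chi(g^{-1}x)=1$. For $u:\Gamma\to\mathbb{R}$, put
\[
\widehat u(x)=\sum_{g\in\Gamma}u(g)\chi(g^{-1}x).
\]
The indices $g$ which contribute near a given point lie within bounded word distance of one of them, say $g_0$. Subtracting $u(g_0)$, we see that
\begin{equation}\label{eq smoothing}
\|d\widehat u\|_{L^p}\leq C_p\|\delta u\|_{p},
\end{equation}
and that $d\widehat u$ and $dd^c\widehat u$ are bounded if $\delta u$ is. Applying this to a small multiple of the word length, we get a smooth proper function $\rho\geq 0$ such that $d\rho$ is bounded, $\pm dd^c\rho\leq\omega/4$, and each $\rho\circ\gamma-\rho$ is bounded.

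We call $\phi\in\cB$ \emph{admissible} if $\pm dd^c\phi\leq\omega/2$. Let $\cH_a$ be the space of $L^2$ holomorphic sections of $L^a$, with the equivalent norms
\[
\|s\|_{a,\phi}^2=\int_{\tX}|s|^2e^{-a\phi}dV.
\]
There is $C_0\geq 1$ such that for all $a\geq 1$, all admissible $\phi$ and all $s\in\cH_a$,
\begin{equation}\label{eq mean}
|s(x)|^2e^{-a\phi(x)}\leq C_0a^n\int_{B(x,1)}|s|^2e^{-a\phi}dV.
\end{equation}
Indeed, in coordinates $z$ of uniform size centered at $x$, the function $|s|^2e^{-a\phi+Ca|z|^2}$ is plurisubharmonic for a uniform $C$, and one averages it over a ball of radius comparable to $a^{-1/2}$.

We use H\"ormander's estimate on complete K\"ahler manifolds \cite[Chapter VIII]{Demailly} in the following form. If $F$ is a Hermitian holomorphic line bundle on $\tX$ with $i\Theta(F)+\Ric(\omega)\geq\lambda\omega$, $\lambda>0$, then every $\bar\partial$-closed $L^2$ form $g$ of type $(0,1)$ with values in $F$ can be written as
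\begin{equation}\label{eq hormander}
g=\bar\partial v,\qquad \|v\|^2\leq\lambda^{-1}\|g\|^2.
\end{equation}

\subsection{Existence of jets}
Let $\cH_a^\rho\subset\cH_a$ consist of the sections with $\int|s|^2e^{a\rho}dV<\infty$.

\begin{lem}\label{lem jets}
For every integer $A\geq 1$, there are an integer $a_0$ and a $\Gamma$-invariant set $Y_A\subset\tX$ of full measure such that $\cH_a^\rho$ generates the jets of order $aA$ at $y$, for all $a\geq a_0$ and all $y\in Y_A$.
\end{lem}

\begin{proof}
Choose $a_0\geq n$ with $\Ric(\omega)\geq-a_0\omega/8$. By the usual construction of peak sections from (\ref{eq hormander}), and by cocompactness, some $\cH_b$ has no base point. Its Bergman function $B=\sum|s_i|^2$, where $(s_i)$ is an orthonormal basis, is smooth, positive and $\Gamma$-invariant. So it lies between two positive constants.

Let $B'$ be the Bergman function of the subspace of sections vanishing to order at least $4bA$ at $y_0$. This subspace has finite codimension, so $B-B'$ is a finite sum of terms $|s|^2$. By (\ref{eq mean}), $B-B'$ tends to $0$ at infinity. Hence the analytic set $\{B'=0\}$ is compact, and $y_0$ is an isolated point of it by (H2). For $\varepsilon\geq 0$, put
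\[
\psi_\varepsilon=\frac{1}{2b}\log(B'+\varepsilon B)-\rho.
\]
For $\varepsilon>0$ this function is smooth, and $\omega+dd^c\psi_\varepsilon\geq\omega/4$.

Let $a\geq a_0$, and let $\sigma$ be a holomorphic section of $L^a$ near $y_0$. Take a cutoff function $\xi$, equal to $1$ near $y_0$, with small support meeting $\{B'=0\}$ only at $y_0$. By (\ref{eq hormander}), we can solve $\bar\partial v_\varepsilon=\bar\partial(\xi\sigma)$ with $\int|v_\varepsilon|^2e^{-a\psi_\varepsilon}dV$ bounded independently of $\varepsilon$. The weights $e^{-a\psi_\varepsilon}$ increase as $\varepsilon\downarrow 0$. Thus a weak limit $v$ solves the same equation, and $\int|v|^2e^{-a\psi_0}dV<\infty$.

Near $y_0$, $v$ is holomorphic and $e^{-a\psi_0}\geq c|z|^{-4aA}$. So $v$ vanishes at $y_0$ to order greater than $2aA-n\geq aA$. Also $e^{-a\psi_0}\geq ce^{a\rho}$ everywhere. Therefore $\xi\sigma-v$ belongs to $\cH_a^\rho$ and has the same jet of order $aA$ as $\sigma$.

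Finitely many such sections generate the jets at $y_0$, hence outside a proper analytic subset. So the set $Y_A$ of points at which the conclusion holds for all $a\geq a_0$ has full measure. It is invariant because the lifts in (H1) preserve $\cH_a^\rho$.
\end{proof}

\subsection{Jet determinants}\label{sec det}
Fix $A$ and $a\geq a_0$, and let $r=\binom{n+aA}{n}$. Choose local coordinates and a local holomorphic frame $e$ of $L$. For $s=\sigma e^a$ and a multi-index $\alpha$, let $\ell_\alpha(s)=\partial^\alpha\sigma(y)/\alpha!$. The bounded operator
\[
J=J(y)=(\ell_\alpha)_{|\alpha|\leq aA}:\cH_a\to\mathbb{C}^r
\]
depends holomorphically on $y$. It is surjective outside a proper analytic subset $Z_a\subset\tX$, and $Z_a\cap Y_A=\emptyset$. For an admissible $\phi$, take adjoints with respect to $\|\cdot\|_{a,\phi}$ and define
\[
R_a(y,\phi)=\frac{1}{ar}\log\det(JJ^*).
\]
The determinant is the squared norm of $\bigwedge_\alpha\ell_\alpha$, so $R_a$ is plurisubharmonic in $y$. Changing the coordinates or the frame adds a pluriharmonic function independent of $\phi$. Thus the positive measure $\Delta_yR_a$ and the difference $R_a(y,\phi)-R_a(y,0)$ are globally defined. Comparing the norms gives
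\begin{equation}\label{eq lip}
|R_a(y,\phi)-R_a(y,\phi')|\leq\sup|\phi-\phi'|,\qquad y\notin Z_a.
\end{equation}

For $y\notin Z_a$, let $P=J^*(JJ^*)^{-1}J$ be the orthogonal projection onto $(\ker J)^\perp$, and let $s_1,\dots,s_r$ be an orthonormal basis of its image. We get a probability measure
\[
\mu_{a,y,\phi}=\frac1r\sum_{i=1}^r|s_i|^2e^{-a\phi}dV.
\]
At each point, $\sum|s_i|^2$ is at most the supremum of $|s|^2$ over unit vectors $s$. By (\ref{eq mean}) and $r\geq(aA)^n/n!$,
\begin{equation}\label{eq density}
\mu_{a,y,\phi}\leq n!\,C_0A^{-n}dV.
\end{equation}

\section{Proof of the main result}

For $f\in\cB$, define
\[
\cE_A(f)=A^{1-n}\sup\Big\{\int_{\tX}|df|^2w\,dV\ \Big|\ 0\leq w\leq 1,\ \int_{\tX}w\,dV\leq A^n\Big\}.
\]
Theorem \ref{thrm main} will be deduced from the following estimate.

\begin{thrm}\label{thrm estimate}
Assume (H1) and (H2). There are probability measures $\nu_A$ on $\tX$, $A=1,2,\dots$, such that for all $\gamma\in\Gamma$ and $f\in\cB$,
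\[
|\nu_A(f\circ\gamma)-\nu_A(f)|^2\leq C_\gamma\,\cE_A(f),
\]
where $C_\gamma$ is independent of $A$ and $f$.
\end{thrm}

\subsection{The local case}
We first work at a single point $y$.

\begin{lem}\label{lem variation}
There is a constant $C_1$, depending only on $(\tX,\omega)$, with the following property. Let $f\in\cB$, let $t_0f$ be admissible, and put $\eta=C_1A^{-1}\cE_A(f)$. For $y\notin Z_a$ and $|t|<t_0$, write $R=R_a(y,tf)$ and $F_a(y,t)=\partial_tR$. Then
\begin{enumerate}
\item $F_a(y,t)=\mu_{a,y,tf}(f)$;
\item $\partial_t^2R+\eta\geq 0$;
\item $|d_yF_a|^2\leq C_1(\partial_t^2R+\eta)\,\Delta_yR$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $t$, and let $\Pi$ be the orthogonal projection onto $\cH_a$ in the space of $L^2$ sections with the weight $e^{-atf}$. Consider the following operators defined on $\cH_a$:
\[
Ts=\Pi(fs),\qquad Hs=(1-\Pi)(fs),\qquad W=(1-P)TP.
\]
The norms of operators below are Hilbert-Schmidt norms.

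The inner product at time $t+h$ is $\langle M_h\,\cdot\,,\cdot\rangle$, where
\[
M_h=\Pi e^{-ahf}=1-ahT+\tfrac12a^2h^2(T^2+H^*H)+O(h^3).
\]
Hence
\[
M_h^{-1}=1+ahT+\tfrac12a^2h^2(T^2-H^*H)+O(h^3).
\]
The adjoint of $J$ at time $t+h$ is $M_h^{-1}J^*$. So $\det(JJ^*)$ is multiplied by the determinant of $PM_h^{-1}P$ on the image of $P$. Expanding the logarithm and using $\tr(PT^2)-\tr\big((PTP)^2\big)=\|W\|^2$, we get
\begin{equation}\label{eq second}
\partial_tR=\frac1r\tr(PT),\qquad \partial_t^2R=\frac ar\big(\|W\|^2-\|HP\|^2\big).
\end{equation}
The first identity is (1).

The section $Hs$ is the solution of $\bar\partial v=s\,\bar\partial f$ with minimal norm. The weighted bundle $L^a$ has curvature at least $a\omega/2$. By (\ref{eq hormander}) and (\ref{eq density}), for $C_1$ large,
\[
\frac ar\|HP\|^2\leq C\mu_{a,y,tf}(|df|^2)\leq\eta.
\]
With (\ref{eq second}), this gives
\begin{equation}\label{eq W}
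\frac ar\|W\|^2\leq\partial_t^2R+\eta,
\end{equation}
and (2) follows.

Now let $\partial$ denote the derivative in one of the coordinates of $y$. Since $J$ is holomorphic,
\[
N:=\bar\partial P=(1-P)(\partial J)^*(JJ^*)^{-1}J.
\]
In particular, $N=(1-P)NP$. Differentiating the determinant, we find
\[
ar\,\partial\bar\partial R=\tr\big((JJ^*)^{-1}(\partial J)(1-P)(\partial J)^*\big)=\|N\|^2.
\]
The operator $T$ does not depend on $y$, so $r\,\bar\partial F_a=\tr(NT)=\tr(NW^*)$. By the Cauchy-Schwarz inequality,
\[
|\bar\partial F_a|^2\leq\frac ar\|W\|^2\,\partial\bar\partial R.
\]
Take coordinates which are orthonormal at $y$ and sum over them. As $F_a$ is real, (3) follows from (\ref{eq W}).
\end{proof}

To use (3), we need an upper bound for $\partial_t^2R$. The next lemma plays the role of the Hodge-index inequality.

\begin{lem}\label{lem concave}
Let $y\in Y_A$, and fix coordinates and a frame near $y$. The limit
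\[
R_\infty(y,\phi)=\lim_{a\to\infty}R_a(y,\phi)
\]
exists and is finite for every admissible $\phi$, and it is concave in $\phi$. Moreover, there is $C_2=C_2(y,A)$ such that $R_\infty(y,\phi)\geq-C_2$ for all admissible $\phi\geq-\rho$.
\end{lem}

\begin{proof}
Order $\mathbb{N}^n$ first by degree and then lexicographically. For $|\alpha|\leq aA$, put
\[
c_a(\alpha,\phi)=\log\sup\big\{|\ell_\alpha(s)|^2\ \big|\ \|s\|_{a,\phi}\leq 1,\ \ell_\beta(s)=0\text{ for all }\beta<\alpha\big\}.
\]
The supremum is the squared distance from $\ell_\alpha$ to the span of the preceding functionals. By the Gram-Schmidt process,
\begin{equation}\label{eq sum}
R_a(y,\phi)=\frac1r\sum_{|\alpha|\leq aA}\frac{c_a(\alpha,\phi)}{a}.
\end{equation}

Let $\phi,\phi'$ be admissible and $\phi''=(a\phi+a'\phi')/(a+a')$. For $s\in\cH_a$ and $s'\in\cH_{a'}$, (\ref{eq mean}) gives
\[
\|ss'\|^2_{a+a',\phi''}\leq C_0\min(a,a')^n\|s\|_{a,\phi}^2\|s'\|^2_{a',\phi'}.
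\]
The first non-zero Taylor term of $ss'$ is the product of those of $s$ and $s'$. Put $\bar c_a=c_a-\log(C_0(2a)^n)$. Since $(a+a')\min(a,a')\leq 2aa'$, we obtain
\begin{equation}\label{eq super}
\bar c_{a+a'}(\alpha+\alpha',\phi'')\geq\bar c_a(\alpha,\phi)+\bar c_{a'}(\alpha',\phi').
\end{equation}

We claim that
\begin{equation}\label{eq lower}
\bar c_a(\alpha,\phi)\geq-C_2a\qquad\text{for all admissible }\phi\geq-\rho.
\end{equation}
For each of the finitely many pairs $(\alpha,a)$ with $a_0\leq a<2a_0$, Lemma \ref{lem jets} gives a section in $\cH_a^\rho$ whose first non-zero Taylor term has exponent $\alpha$. Its norm is bounded uniformly in $\phi\geq-\rho$, so (\ref{eq lower}) holds for these pairs. Every pair with $a\geq a_0$ and $|\alpha|\leq aA$ is a sum of such pairs, and the claim follows from (\ref{eq super}).

Now fix an admissible $\phi$ and omit it from the notation. Adding a constant to $\phi$ makes (\ref{eq lower}) applicable, and the Cauchy estimates give an upper bound. Thus $|\bar c_a(\alpha)|\leq Ca$, with $C=C(y,A,\phi)$.

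Let $x$ be an interior point of the simplex $\Sigma=\{x\in\mathbb{R}_{\geq 0}^n\mid\sum x_i\leq A\}$. Take two sequences of pairs with $a_k,b_l\to\infty$, $\alpha_k/a_k\to x$ and $\beta_l/b_l\to x$. Fix $0<\varepsilon<1$, and take $k$ so large that
\[
x_k=x+\frac{1-\varepsilon}{\varepsilon}\Big(x-\frac{\alpha_k}{a_k}\Big)
\]
is interior to $\Sigma$. Write
\[
(\beta_l,b_l)=q_l(\alpha_k,a_k)+(\beta_l',b_l'),\qquad q_l=\lfloor(1-\varepsilon)b_l/a_k\rfloor.
\]
As $l\to\infty$, we have $b_l'/b_l\to\varepsilon$ and $\beta_l'/b_l'\to x_k$. So $\beta_l'\in b_l'\Sigma$ and $b_l'\geq a_0$ for large $l$, and (\ref{eq super}) yields
\[
\liminf_{l\to\infty}\frac{\bar c_{b_l}(\beta_l)}{b_l}\geq(1-\varepsilon)\frac{\bar c_{a_k}(\alpha_k)}{a_k}-C\varepsilon.
\]
Take the upper limit in $k$, and then let $\varepsilon\to 0$. The two sequences being arbitrary, $c_a(\alpha,\phi)/a$ has a limit $c(x,\phi)$ as $a\to\infty$ and $\alpha/a\to x$. By (\ref{eq sum}) and bounded convergence,
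\[
R_\infty(y,\phi)=\frac{1}{\vol(\Sigma)}\int_\Sigma c(x,\phi)\,dx.
\]

Taking $a=a'$ and $\alpha=\alpha'$ in (\ref{eq super}), we see that $c(x,\cdot)$ is midpoint concave. Hence so is $R_\infty(y,\cdot)$, which is then concave by (\ref{eq lip}). The lower bound follows from (\ref{eq lower}).
\end{proof}

\begin{lem}\label{lem measure}
Let $y\in Y_A$. For $f$ and $t_0$ as in Lemma \ref{lem variation}, the functions $F_a(y,\cdot)$ converge pointwise on $(-t_0,t_0)$ to a continuous function $F_\infty(y,\cdot)$. There is a probability measure $\mu_y$ on $\tX$ such that $F_\infty(y,0)=\mu_y(f)$ for all $f\in\cB$. Furthermore, $\mu_{\gamma y}(f)=\mu_y(f\circ\gamma)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem variation}, $R_a(y,tf)+\eta t^2/2$ is convex in $t$, and so is its limit. On the other hand, $R_\infty(y,tf)$ is concave. It is therefore of class $C^1$. When convex functions converge to a differentiable function, their derivatives converge. This proves the first statement.

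Thus $\mu_y(f):=\lim_a\mu_{a,y,0}(f)$ exists for every $f\in\cB$. It is a positive linear functional with $\mu_y(1)=1$. We check that no mass escapes to infinity. Let $\theta$ be a smooth nondecreasing function on $[0,\infty)$, with $\theta(x)\leq x$, equal to $x$ on $[0,1]$ and constant on $[2,\infty)$. Put $\rho_k=k\theta(\rho/k)\in\cB$. There is $0<\lambda\leq 1$, independent of $k\geq 1$, such that $-\lambda\rho_k$ is admissible. Since $-\lambda\rho_k\geq-\rho$, Lemma \ref{lem concave} gives
\[
-C_2\leq R_\infty(y,-\lambda\rho_k)\leq R_\infty(y,0)-\lambda\mu_y(\rho_k).
\]
So $\mu_y(\rho_k)$ is bounded in $k$. If $f\in\cB$ vanishes on the compact set $\{\rho\leq k\}$, then $|f|\leq\rho_k\sup|f|/k$, and hence $|\mu_y(f)|\leq C(y,A)\sup|f|/k$. Consequently, the Radon measure defined by the restriction of $\mu_y$ to $C_c^\infty(\tX)$ has mass $1$ and represents $\mu_y$ on all of $\cB$.

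Finally, a lift of $\gamma$ acts unitarily on $(\cH_a,\|\cdot\|_{a,0})$ and maps $\ker J(y)$ onto $\ker J(\gamma y)$. This gives the equivariance.
\end{proof}

\subsection{The global case}\label{sec global}
The remaining factor in Lemma \ref{lem variation} (3) is controlled by a cohomology class on $X$.

\begin{lem}\label{lem mass}
For every open set $U\Subset\tX$ there is $C_U$, independent of $a$ and $A$, such that for all admissible $\phi$ with $|\phi|\leq 1$,
\[
\int_{U\setminus Z_a}\Delta_yR_a(y,\phi)\,dV\leq C_UA.
\]
\end{lem}

\begin{proof}
The bundle of jets of order $aA$ of $L^a$ has a filtration with quotients $\mathrm{Sym}^jT^*\tX\otimes L^a$, $0\leq j\leq aA$. Its determinant is $L^{ar}\otimes K_{\tX}^{q}$, where
\[
q=\frac1n\sum_{|\alpha|\leq aA}|\alpha|=\frac{arA}{n+1}.
\]
Therefore the function
\[
\varphi=R_a(y,0)+\log|e|^2+\frac{A}{n+1}\log|dy_1\wedge\dots\wedge dy_n|^2
\]
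is independent of the coordinates and of the frame. By (H1) it is $\Gamma$-invariant, so it descends to an integrable function on $X$. The positive current
\[
dd^cR_a(\cdot,0)=\omega-\frac{A}{n+1}\Ric(\omega)+dd^c\varphi
\]
also descends to $X$. By the Stokes formula, its integral against $\omega^{n-1}$ over $X$ is at most $CA$.

Choose $0\leq\xi\in C_c^\infty(\tX)$ equal to $1$ on $U$. The integral of $\xi$ against the positive measure $\Delta R_a(\cdot,0)$ is then at most $C(\xi)A$. By (\ref{eq lip}), replacing $0$ by $\phi$ changes this integral by at most $\int|\Delta\xi|\,dV$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm estimate}]
Fix a ball $D\Subset\tX$, and define
\[
\nu_A=\frac{1}{\vol(D)}\int_D\mu_y\,dV(y).
\]
Here $\mu_y(f)$ is measurable in $y$, being a pointwise limit. By Lemma \ref{lem measure}, $\nu_A(f)$ and $\nu_A(f\circ\gamma)$ are the averages of $F_\infty(\cdot,0)$ over $D$ and $\gamma D$. Choose a connected open set $U\Subset\tX$ with smooth boundary which contains $D\cup\gamma D$. Below, $C$ denotes constants which depend only on $(\tX,\omega)$, $D$ and $U$.

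Let $0<\tau<t_0$ satisfy $\tau\sup|f|\leq 1$, and put
\[
k_\tau(t)=\frac{\tau-|t|}{\tau^2},\qquad G_a(y)=\int_{-\tau}^{\tau}F_a(y,t)k_\tau(t)\,dt.
\]
The function $k_\tau$ is a probability density on $[-\tau,\tau]$. Integrating by parts,
\[
\epsilon_a(y):=\int_{-\tau}^\tau\partial_t^2R_a(y,tf)k_\tau(t)\,dt=\frac{R_a(y,\tau f)+R_a(y,-\tau f)-2R_a(y,0)}{\tau^2}.
\]
Apply Lemma \ref{lem variation} (3), the Cauchy-Schwarz inequality for the measure $k_\tau\,dt\,dV$, and Lemma \ref{lem mass}. We get
\[
\Big(\int_{U\setminus Z_a}|dG_a|\,dV\Big)^2\leq CA\int_U(\eta+\epsilon_a)\,dV.
\]
The function $G_a$ is bounded by $\sup|f|$. It is smooth outside the closed set $Z_a$, whose $(2n-1)$-dimensional Hausdorff measure is zero. So $G_a\in W^{1,1}(U)$, and the Poincar\'e inequality gives
\begin{equation}\label{eq poincare}
\Big|\int_{\gamma D}G_a\,dV-\int_DG_a\,dV\Big|^2\leq CA\int_U(\eta+\epsilon_a)\,dV.
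\end{equation}

By (\ref{eq lip}), $|\epsilon_a|\leq 2/\tau^2$. By Lemma \ref{lem concave}, $\epsilon_a(y)$ has a non-positive limit for every $y\in Y_A$. Hence the limit of the right-hand side of (\ref{eq poincare}) as $a\to\infty$ is at most $CA\eta=CC_1\cE_A(f)$. On the left-hand side, let first $a\to\infty$ and then $\tau\to 0$. By Lemma \ref{lem measure} and bounded convergence, it tends to $\vol(D)^2|\nu_A(f\circ\gamma)-\nu_A(f)|^2$.
\end{proof}

\begin{prop}\label{prop vanishing}
Assume (H1) and (H2), and that $\Gamma$ is non-amenable. Then $H^1(\Gamma,\ell^p\Gamma)=0$ for $1<p\leq 2n$.
\end{prop}

\begin{proof}
Let $f\in\cB$ with $df\in L^{2n}$. Every $w$ in the definition of $\cE_A$ satisfies $\|w\|_{L^{n/(n-1)}}\leq A^{n-1}$. For any compact set $K$, H\"older's inequality gives
\[
\cE_A(f)\leq A^{1-n}\int_K|df|^2dV+\|df\|^2_{L^{2n}(\tX\setminus K)}.
\]
Since $n\geq 2$, it follows that
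\begin{equation}\label{eq decay}
\cE_A(f)\leq\|df\|_{L^{2n}}^2,\qquad\lim_{A\to\infty}\cE_A(f)=0.
\end{equation}

For $u:\Gamma\to\mathbb{R}$, write $u^\gamma(g)=u(\gamma g)$, so that $\widehat{u^\gamma}=\widehat u\circ\gamma$. Let $Qu=|S|^{-1}\sum_{s\in S}u^s$. By Kesten's theorem \cite{Kesten}, $Q$ has norm less than $1$ on $\ell^2\Gamma$. By interpolation, the same holds on $\ell^p\Gamma$ for all $1<p<\infty$. Left translations commute with $\delta$, so there is $\kappa<1$ with
\begin{equation}\label{eq gap}
\|\delta Q^ku\|_{2n}\leq\kappa^k\|\delta u\|_{2n}.
\end{equation}
Assume that $\delta u\in\ell^{2n}$. At the identity element, $|Qu(1)-u(1)|\leq\|\delta u\|_{2n}$. Thus by (\ref{eq gap}), $Q^ku$ converges pointwise to a constant $\beta(u)$, which is linear in $u$ and satisfies
\begin{equation}\label{eq beta}
|u(1)-\beta(u)|\leq(1-\kappa)^{-1}\|\delta u\|_{2n}.
\end{equation}

We claim that $\beta(u^\gamma)=\beta(u)$ for all $\gamma$. Suppose first that $u$ is bounded. The functions $f_k=\widehat{Q^ku}$ belong to $\cB$, are uniformly bounded, and converge pointwise to $\beta(u)$. So $\nu_A(f_k)\to\beta(u)$ as $k\to\infty$. Since $f_{k+1}=|S|^{-1}\sum_sf_k\circ s$, Theorem \ref{thrm estimate} gives
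\[
|\nu_A(\widehat u)-\beta(u)|\leq\sum_{k\geq 0}|\nu_A(f_{k+1})-\nu_A(f_k)|\leq C\sum_{k\geq 0}\cE_A(f_k)^{1/2}.
\]
By (\ref{eq smoothing}), (\ref{eq decay}) and (\ref{eq gap}), the $k$-th term is at most $C\kappa^k\|\delta u\|_{2n}$ and tends to $0$ as $A\to\infty$. Hence $\nu_A(\widehat u)\to\beta(u)$. In the same way, $\nu_A(\widehat u\circ\gamma)\to\beta(u^\gamma)$. The two limits agree by Theorem \ref{thrm estimate} and (\ref{eq decay}).

For general $u$, the truncations $u_j=\max(-j,\min(u,j))$ converge pointwise to $u$, and $\delta u_j\to\delta u$ in $\ell^{2n}$. So the claim follows from (\ref{eq beta}).

By (\ref{eq beta}) and the Hahn-Banach theorem, there is a continuous linear form $\Lambda$ on $\ell^{2n}(\Gamma\times S)$ such that $u(1)-\beta(u)=\Lambda(\delta u)$ whenever $\delta u\in\ell^{2n}$. The claim now gives
\[
u(\gamma)-\beta(u)=\Lambda(\delta u^\gamma).
\]
The translates $\delta u^\gamma$ tend weakly to $0$ as $\gamma\to\infty$. Therefore $v=u-\beta(u)$ tends to $0$ at infinity.

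Finally, let $\delta u\in\ell^p$ with $1<p\leq 2n$. Then $\delta u\in\ell^{2n}$, so the function $v_\varepsilon=\operatorname{sgn}(v)\max(|v|-\varepsilon,0)$ has finite support for $\varepsilon>0$. The average of the right translations by $S$ also has norm less than $1$ on $\ell^p\Gamma$. Hence
\[
\|v_\varepsilon\|_p\leq C\|\delta v_\varepsilon\|_p\leq C\|\delta u\|_p.
\]
Letting $\varepsilon\to 0$, we conclude that $u\in\ell^p\Gamma+\mathbb{R}$.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{thrm main}]
It suffices to produce a covering of dimension $m$ with group $\Gamma$ which satisfies (H1) and (H2), and to apply Proposition \ref{prop vanishing}.

In case (1), take a very general point $x\in X$. Then $sh_\Gamma$ is a submersion at $x$. Let $F$ be its fiber through $x$, and let $Y$ be a general complete intersection of $\dim X-m$ hypersurfaces of large degree through $x$. By the theorems of Bertini and Lefschetz, $Y$ is smooth and connected, it meets $F$ transversally at $x$, and $\pi_1(Y)\to\pi_1(X)$ is surjective. So the $\Gamma$-covering of $X$ restricts to a connected covering $\widetilde Y\to Y$. The lift of a positive line bundle on $Y$ gives (H1).

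Let $Z\subset\widetilde Y$ be an irreducible compact analytic set through a point over $x$. Its image is a subvariety through $x$. The fundamental group of the normalization of this subvariety has finite image in $\Gamma$, because $Z$ is compact. So the subvariety lies in $F\cap Y$, where $x$ is isolated. Thus $Z$ is a point, and (H2) holds.

In case (2), write $\omega=d\vartheta$ on the universal covering, with $\vartheta$ real. The unitary connection $d-i\vartheta$ on the trivial bundle has curvature of type $(1,1)$. It defines a Hermitian holomorphic line bundle with $i\Theta=\omega$. Each closed form $\gamma^*\vartheta-\vartheta$ is exact, and a primitive gives the gauge transformation required in (H1). By the Stokes formula, there is no compact analytic subset of positive dimension, so (H2) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor fibration}]
The Shafarevich dimension is positive since $\Gamma$ is infinite, and it is less than $2$ by Theorem \ref{thrm main}. An almost holomorphic map to a curve is holomorphic, so $sh_\Gamma$ is the required map. The quotient of $\pi_1(X)$ by the image of the fundamental group of a general fiber is the orbifold fundamental group of the base. If $\Gamma=\pi_1(X)$, this quotient is non-amenable, hence cocompact Fuchsian.
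\end{proof}

\begin{proof}[Proof of Corollary \ref{cor exponent}]
By the ping-pong lemma, $\Gamma$ contains a non-abelian free group, so it is non-amenable. In a $\mathrm{CAT}(-1)$ space, the Gromov product based at $o$ satisfies
\[
e^{-(x|y)}\leq e^{-(x|z)}+e^{-(z|y)}
\]
for all $x,y,z$, see \cite{NS}. Let $g\in\Gamma$ be loxodromic. Along a subsequence of $k\to+\infty$, the limit $u(\gamma)=\lim e^{-(\gamma o|g^ko)}$ exists for every $\gamma$. For $s\in S$,
\[
|u(\gamma s)-u(\gamma)|\leq e^{-(\gamma o|\gamma so)}\leq e^{\dist(o,so)}e^{-\dist(o,\gamma o)}.
\]
If the series converged, then $\delta u\in\ell^{2m}$, and $u$ would have a limit at infinity by Theorem \ref{thrm main}. But $j\mapsto g^jo$ is a quasi-geodesic. So as $j\to+\infty$, $u(g^j)$ tends to $0$, while $u(g^{-j})$ stays bounded away from $0$. This is a contradiction.
\end{proof}

\section{Further remarks}

\subsection{Dirichlet energy and $m$-positivity}
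By (\ref{eq second}), the concavity in Lemma \ref{lem concave} compares two energies of $f$. We record the classical counterpart which suggested this comparison. It is not used above.

Let $\omega$ be a K\"ahler form on a manifold of dimension $n$, and let $2\leq m\leq n$. A real $(1,1)$ form $\alpha$ is $m$-positive if $\alpha^j\wedge\omega^{n-j}>0$ for $1\leq j\leq m$. These forms make up a convex cone, and $\alpha^{m-1}\wedge\omega^{n-m}$ is then strictly positive. The pointwise Hodge-index theorem of \cite{XiaoIndex} says that, for a real $(1,1)$ form $\Phi$ and $\Omega=\alpha^{m-2}\wedge\omega^{n-m}$,
\[
\Omega\wedge\alpha\wedge\Phi=0\quad\Longrightarrow\quad\Omega\wedge\Phi^2\leq 0.
\]

\begin{prop}\label{prop dirichlet}
Let $U$ be a relatively compact domain with non-empty smooth boundary, and let $\psi\in C_c^\infty(U)$ satisfy $\psi\leq 0$. Put $\omega_t=\omega+t\,dd^c\psi$, and assume that $\omega_1$ is $m$-positive. For a smooth real function $f$ on $\partial U$, the energy
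\[
E(t)=\min_{h|_{\partial U}=f}\int_Ui\partial h\wedge\bar\partial h\wedge\omega_t^{m-1}\wedge\omega^{n-m}
\]
is nonincreasing on $[0,1]$.
\end{prop}

\begin{proof}
Put $\Omega_t=\omega_t^{m-2}\wedge\omega^{n-m}$. The minimizer $h_t$ solves the elliptic equation $\Omega_t\wedge\omega_t\wedge dd^ch_t=0$, and it is smooth in $t$. Its variation does not contribute to $E'(t)$. Since $dd^c(i\partial h\wedge\bar\partial h)=-(dd^ch)^2$, integration by parts gives
\[
E'(t)=(m-1)\int_U(-\psi)\,\Omega_t\wedge(dd^ch_t)^2\leq 0.\qedhere
\]
\end{proof}

\subsection{Open cases}
Projectivity enters only through (H1) and the choice of the complete intersection $Y$. We expect case (1) of Theorem \ref{thrm main} to hold for every compact K\"ahler manifold, but this is not proved here. It would require a transcendental substitute for $R_a$.

The argument is also specific to degree one. It would be interesting to know whether, in case (2), the reduced $L^p$-cohomology of the universal covering vanishes in degree $k$ whenever $2\leq k<m$ and $2\leq p\leq 2m/k$.

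\begin{thebibliography}{BMV05}

\bibitem[ABR92]{ABR}
D.~Arapura, P.~Bressler, and M.~Ramachandran, \emph{On the fundamental group of a compact K\"ahler manifold}, Duke Math. J. \textbf{68} (1992), 477--488.

\bibitem[Ber09]{Berndtsson}
B.~Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. (2) \textbf{169} (2009), 531--560.

\bibitem[BMV05]{BMV}
M.~Bourdon, F.~Martin, and A.~Valette, \emph{Vanishing and non-vanishing for the first $L^p$-cohomology of groups}, Comment. Math. Helv. \textbf{80} (2005), 377--389.

\bibitem[Bou96]{Bourdon}
M.~Bourdon, \emph{Sur le birapport au bord des $\mathrm{CAT}(-1)$-espaces}, Publ. Math. IH\'ES \textbf{83} (1996), 95--104.

\bibitem[Cam94]{Campana}
F.~Campana, \emph{Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Soc. Math. France \textbf{122} (1994), 255--284.

\bibitem[Dem12]{Demailly}
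J.-P.~Demailly, \emph{Complex analytic and differential geometry}, online book, Institut Fourier, 2012.

\bibitem[DG05]{DG}
T.~Delzant and M.~Gromov, \emph{Cuts in K\"ahler groups}, Infinite groups: geometric, combinatorial and dynamical aspects, Progr. Math., vol.~248, Birkh\"auser, 2005, pp.~31--55.

\bibitem[Gou15]{Gournay}
A.~Gournay, \emph{Boundary values, random walks, and $\ell^p$-cohomology in degree one}, Groups Geom. Dyn. \textbf{9} (2015), 1153--1184.

\bibitem[Gro89]{Gromov}
M.~Gromov, \emph{Sur le groupe fondamental d'une vari\'et\'e k\"ahl\'erienne}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{308} (1989), 67--70.

\bibitem[Ham90]{Hamenstadt}
U.~Hamenst\"adt, \emph{Entropy-rigidity of locally symmetric spaces of negative curvature}, Ann. of Math. (2) \textbf{131} (1990), 35--51.

\bibitem[Kes59]{Kesten}
H.~Kesten, \emph{Full Banach mean values on countable groups}, Math. Scand. \textbf{7} (1959), 146--156.

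\bibitem[Kol93]{Kollar}
J.~Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. \textbf{113} (1993), 177--215.

\bibitem[NR98]{NR98}
T.~Napier and M.~Ramachandran, \emph{The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology of K\"ahler manifolds}, J. Amer. Math. Soc. \textbf{11} (1998), 375--396.

\bibitem[NR01]{NR01}
T.~Napier and M.~Ramachandran, \emph{Hyperbolic K\"ahler manifolds and proper holomorphic mappings to Riemann surfaces}, Geom. Funct. Anal. \textbf{11} (2001), 382--406.

\bibitem[N\v{S}16]{NS}
B.~Nica and J.~\v{S}pakula, \emph{Strong hyperbolicity}, Groups Geom. Dyn. \textbf{10} (2016), 951--964.

\bibitem[Pan89]{Pansu}
P.~Pansu, \emph{Cohomologie $L^p$ des vari\'et\'es \`a courbure n\'egative, cas du degr\'e $1$}, Rend. Sem. Mat. Univ. Politec. Torino (1989), special issue, 95--120.

\bibitem[RWN17]{RWN}
J.~Ross and D.~Witt Nystr\"om, \emph{Envelopes of positive metrics with prescribed singularities}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{26} (2017), 687--728.

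\bibitem[Tak03]{Takayama}
S.~Takayama, \emph{Seshadri constants and a criterion for bigness of pseudo-effective line bundles}, Math. Z. \textbf{243} (2003), 179--199.

\bibitem[WN14]{WN14}
D.~Witt Nystr\"om, \emph{Transforming metrics on a line bundle to the Okounkov body}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{47} (2014), 1111--1161.

\bibitem[WN18]{WN18}
D.~Witt Nystr\"om, \emph{Canonical growth conditions associated to ample line bundles}, Duke Math. J. \textbf{167} (2018), 449--495.

\bibitem[Xia18a]{XiaoIndex}
J.~Xiao, \emph{Hodge-index type inequalities, hyperbolic polynomials and complex Hessian equations}, arXiv:1810.04662 (2018).

\bibitem[Xia18b]{XiaoHRR}
J.~Xiao, \emph{Mixed Hodge-Riemann bilinear relations and $m$-positivity}, arXiv preprint (2018).

\end{thebibliography}

\end{document}
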